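\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\step}[1]{\smallskip\noindent{\em #1} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\Large Low Temperature Asymptotics for a Driven Chain of Anharmonic Oscillators without Recurrence Assumptions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Rey-Bellet and Thomas described the low temperature steady state of an anharmonic chain between two heat reservoirs by a variational principle. They assumed the existence of the steady state, a uniform bound on hitting times, and finitely many classes of equilibria. For confining chains with a bounded set of equilibria, we prove without these assumptions that the principle gives the pointwise asymptotics of every stationary density, up to normalization. For one-dimensional oscillators with polynomial potentials of arbitrary degrees we obtain the full, normalized large deviation principle. An example shows that the normalization can fail for other potentials. A second example disproves the two-sided bound on the rate function stated by Rey-Bellet and Thomas; we prove that bound when the energy has connected sublevel sets.
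\end{abstract}

\section{Introduction}

We study the heat conduction model of Eckmann, Pillet and Rey-Bellet \cite{EPR1}, a chain of $n\ge2$ oscillators in $\R^d$ whose ends are driven by reservoirs at temperatures $T_1$ and $T_n$. Rey-Bellet and Thomas \cite{RT1} proved that its steady state is of order $\exp(-W/\eps)$ when the mean temperature $\eps$ is small, and gave a variational formula for $W$. Their theorem rests on a recurrence hypothesis. We show that without it the formula still holds, pointwise, up to normalization. The normalization is correct for all polynomial chains with $d=1$, and it can be wrong for other chains.

The state is $x=(p,q,r)\in X=\R^N$, $N=2d(n+1)$, where $r=(r_1,r_n)$ describes the reservoirs. The potentials $U^{(1)},U^{(2)}$ are smooth, and $\gamma,\lambda>0$. With the energy
\[
G=\frac{|p|^2}2+\sum_{i=1}^nU^{(1)}(q_i)+\sum_{i=1}^{n-1}U^{(2)}(q_i-q_{i+1})
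+\sum_{b=1,n}\Big(\frac{|r_b|^2}{2\lambda^2}-r_b\cdot q_b\Big),
\]
the equations of motion are
\begin{equation}\label{sde}
\dot q=\nabla_pG,\quad \dot p=-\nabla_qG,\quad
dr_b=-\gamma\lambda^2\nabla_{r_b}G\,dt+(2\gamma\lambda^2T_b)^{1/2}dw_b .
\end{equation}
Put $s_b=r_b-\lambda^2q_b$. Let $U_i(y)=U^{(1)}(y)-\lambda^2|y|^2/2$ for $i=1,n$, and $U_i=U^{(1)}$ otherwise. Then
\[
G=\frac{|p|^2}2+\frac{|s|^2}{2\lambda^2}+\Phi(q),\qquad
\Phi(q)=\sum_iU_i(q_i)+\sum_iU^{(2)}(q_i-q_{i+1}).
\]
We write $Y$ for the drift of \eqref{sde}, $L=Y\cdot\nabla+\gamma\lambda^2\sum_bT_b\Delta_{r_b}$ for the generator, and $P_t$ for the semigroup. A {\em steady state} is an invariant probability measure. A {\em stationary density} is a smooth solution $\rho\ge0$, $\rho\not\equiv0$, of $L^*\rho=0$; it need not be integrable. The {\em low temperature limit} is any limit along which $T_1,T_n\ge0$ and
\[
0<\eps=\frac{T_1+T_n}2\to0,\qquad \frac{T_1-T_n}{T_1+T_n}\to\eta\in[-1,1].
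\]

For a control $u=(u_1,u_n)$, let $\sigma u$ be the vector with components $(2\gamma\lambda^2(1+\eta))^{1/2}u_1$ along $r_1$ and $(2\gamma\lambda^2(1-\eta))^{1/2}u_n$ along $r_n$. The action of a path $\phi:[0,t]\to X$ is
\[
I(\phi)=\inf\Big\{\frac12\int_0^t|u|^2\ :\ \dot\phi=Y(\phi)+\sigma u\Big\}.
\]
The cost $V(x,y)$ is the infimum of $I$ over paths of any duration from $x$ to $y$, and $\bar V(x,y)=V(x,y)+V(y,x)$. We add a superscript $(\eta)$ when needed. Let $K=\{\nabla G=0\}$. Points $a,b\in K$ are equivalent if $\bar V(a,b)=0$. Our conditions are the following.

\begin{itemize}
\item {\bf K0} $G(x)\to\infty$ as $|x|\to\infty$, and $K$ is bounded.
\item {\bf K2} The Hessian of $U^{(2)}$ is positive definite, and $\nabla U^{(2)}$ is a diffeomorphism of $\R^d$.
\end{itemize}

\begin{remark}{\rm
{\bf K2} is the convexity condition of \cite{RT1}, in the form in which it is used there. {\bf K0} replaces their condition {\bf K1}. The latter asks that a steady state exist, that $K$ consist of finitely many compact equivalence classes, and that the mean hitting time of each neighborhood of $K$ be bounded uniformly for $0\le\eps\le\eps_0$.}
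\end{remark}

Let $F\subset K$ be finite. For $a\in F$, let $\cT_F(a)$ be the minimum of $\sum_{b\to c}V(b,c)$ over the spanning trees of $F$ whose arrows point towards $a$. Set
\[
W_F(x)=\min_{a\in F}\big(\cT_F(a)+V(a,x)\big)-\min_F\cT_F,\qquad
{\rm mesh}(F)=\sup_{a\in K}\min_{b\in F}\bar V(a,b).
\]
If there are finitely many classes, a set of representatives has mesh zero, and $W_F$ is then the function of \cite{RT1}. Our first result needs no growth condition.

\begin{theorem}\label{ratio}
Assume {\bf K0} and {\bf K2}, and let $\eta\in[-1,1]$.

(i) As ${\rm mesh}(F)\to0$, $W_F$ converges locally uniformly to a locally Lipschitz function $W=W^{(\eta)}$. One has $\min W=0$ and $W\ge(G-\max_KG)/(1+|\eta|)$.

(ii) Any stationary densities $\rho_\eps$ are positive, and in the low temperature limit
\[
\eps\log\frac{\rho_\eps(x)}{\rho_\eps(y)}\to W(y)-W(x)
\]
locally uniformly on $X\times X$.
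\end{theorem}

We determine the normalization under either of the next two conditions.

\begin{itemize}
\item {\bf P} $d=1$, the potentials are polynomials, and $G\to\infty$ at infinity.
\item {\bf H} There are $2\le k\le\ell$ such that $A^{-k}U_i(A\,\cdot)\to U_i^\infty$ and $A^{-\ell}U^{(2)}(A\,\cdot)\to U^\infty$ in $C^1_{\rm loc}(\R^d)$ as $A\to\infty$, with $U^\infty$ strictly convex. If $k<\ell$, then $\sum_iU_i^\infty(y)>0$ for $y\ne0$. If $k=\ell$, then $\sum_iU_i^\infty(q_i)+\sum_iU^\infty(q_i-q_{i+1})>0$ for $q\ne0$.
\end{itemize}

\begin{theorem}\label{full}
Assume {\bf K2} and either {\bf P} or {\bf H}. Then {\bf K0} holds, and there is a unique steady state $\mu_\eps=\rho_\eps\,dx$ whenever $T_1+T_n>0$. In the low temperature limit $-\eps\log\rho_\eps\to W$ locally uniformly, and for every Borel set $B\subset X$,
\[
-\inf_{B^\circ}W\le\liminf\eps\log\mu_\eps(B)\le\limsup\eps\log\mu_\eps(B)\le-\inf_{\overline B}W .
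\]
\end{theorem}

The main theorem of \cite{RT1} also states that
\begin{equation}\label{bound}
\frac{G-\min G}{1+|\eta|}\le W^{(\eta)}\le\frac{G-\min G}{1-|\eta|}.
\end{equation}
This requires a further hypothesis.

\begin{theorem}\label{onewell}
Assume {\bf K0} and {\bf K2}, and suppose that the sets $\{G\le E\}$ are connected. Then $W=V(a_0,\cdot)$ for any minimizer $a_0$ of $G$, and \eqref{bound} holds for $|\eta|<1$.
\end{theorem}

The additional hypotheses of Theorems \ref{onewell} and \ref{full} cannot be omitted.

\begin{theorem}\label{examples}
Let $0<\eta<1$ and $T_1=(1+\eta)\eps$, $T_n=(1-\eta)\eps$.

(i) There is a chain with $n=2$, $d=1$, satisfying {\bf K1}, {\bf K2} and {\bf H}, for which $G$ has a unique global minimizer $a$ while $W$ vanishes only at a point $b\ne a$. Both inequalities in \eqref{bound} fail for this chain.

(ii) There is a chain with $n=2$, $d=3$, satisfying {\bf K0} and {\bf K2}, with the following properties. The set $K$ is one point, $e^{-G/T}$ is integrable for all $T>0$, and a steady state $\mu_\eps$ exists for all $\eps>0$. Yet $\liminf_{\eps\to0}\eps\log\mu_\eps(B)=-\infty$ for every bounded $B$.
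\end{theorem}

\begin{remark}{\rm
Steady states were constructed in \cite{EPR1,EH,RT2}, and for Langevin reservoirs in \cite{Ca,CEHR}, when the coupling grows at least as fast as the pinning. This is the regime of {\bf H}, and there we adapt the scaling argument of \cite{RT2}. Condition {\bf P} also allows the pinning to dominate, as it does in the $\phi^4$ chain. Breathers then dissipate very slowly. Hairer and Mattingly \cite{HM} used averaging to construct the steady state of three such oscillators between Langevin reservoirs; see \cite{CEP} for rotors. We need an estimate for every length and every coupling degree which is uniform down to zero temperature. To get it we combine averaging with the resonant zones and the convexity of Nekhoroshev theory \cite{Ne}. When $d\ge2$ and the pinning dominates, Theorem \ref{ratio} applies, but we do not determine the normalization.}
\end{remark}

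\begin{remark}{\rm
The tree formula is due to Freidlin and Wentzell \cite{FW}; see \cite{GH} for its relation to weak KAM theory. Puhalskii \cite{Pu} characterized it by a balance of fluxes, assuming exponential tightness and a locally finite set of equilibria. We use his balance equations without these assumptions, together with a Sard lemma of the kind proved in \cite{FFR}. Theorem \ref{examples}(i) is a form of Landauer's blowtorch effect \cite{La,MN}. The chain in (ii) is propelled by the torque of a Brownian gyrator \cite{FR}.}
\end{remark}

Section \ref{control} collects the control estimates. Theorem \ref{ratio} is proved in Section \ref{asym} and Theorem \ref{full} in Section \ref{hit}. Section \ref{rate} contains the proofs of Theorems \ref{onewell} and \ref{examples}(i), and Section \ref{escape} that of Theorem \ref{examples}(ii).

\section{Sample paths and control theory}\label{control}

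In this section and the next we assume {\bf K0} and {\bf K2}. By reversing the numbering of the chain we may suppose $T_1\ge T_n$, so that $\eps\le T_1\le2\eps$.

\subsection{The forced flow}

A {\em forcing} is a continuous path $g=(g_1,g_n)$ in the $r$-directions with $g(0)=0$. Let $S_t(x,g)$ be the solution at time $t$ of $\phi(t)=x+\int_0^tY(\phi)+g(t)$. Define $\hat S_t$ in the same way with $-Y$. Both exist for all $t$, since the derivative of $G$ along $\phi-g$ is at most $C(1+G-\min G)$. Both are $C^1$ in $(x,g)$, with the supremum norm $\|g\|$.

The process is $x(t)=S_t(x,g)$ with $g_b=(2\gamma\lambda^2T_b)^{1/2}w_b$. Schilder's theorem and the contraction principle \cite{DZ} give the sample path principle in the following form. If $x_\eps\to x$, the process started at $x_\eps$ satisfies the large deviation principle on $C([0,t];X)$, with rate function $I$ on paths starting at $x$ and $+\infty$ on other paths.

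Along a controlled path, $\dot G=-\gamma\lambda^2|\nabla_rG|^2+\nabla G\cdot\sigma u$. Completing the square gives
\begin{equation}\label{energy}
G(\phi(t))-G(\phi(0))\le(1+|\eta|)I(\phi).
\end{equation}

Order the coordinates as $(x^0,\dots,x^{2n+1})=(r_1,p_1,q_1,\dots,p_n,q_n,r_n)$. For $j\ge1$, the component $Y^j$ depends only on $x^{j-1},\dots,x^{2n+1}$, and by {\bf K2} it is a diffeomorphism of $\R^d$ in $x^{j-1}$. Hence the $\partial_{r_1}$ and their iterated brackets with $Y$ span $X$. By H\"ormander's theorem \cite{Ho}, every measure solving $L^*\mu=0$ has a smooth density.

\subsection{Controllability and dissipation}

The following lemma is a version, for one reservoir, of results in \cite{EPR2,RT1}.

\begin{lemma}\label{diss}
(i) Any two points are joined by a controlled path with $u_n=0$. In particular $V<\infty$.

(ii) Let $B$ be an open neighborhood of $K$, let $B_0$ be bounded, and let $h>0$. There is an integer $m$ such that $I(\phi)>h$ whenever $\phi(0)\in B_0$ and $\phi(1),\dots,\phi(m)\notin B$.
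\end{lemma}

\pf When $u_n=0$, the triangular structure shows that $x\mapsto(r_n,\dot r_n,\dots,r_n^{(2n+1)})$ is a diffeomorphism. It also shows that any smooth curve $r_n(t)$ determines successively $x^{2n},\dots,x^0,u_1$. Polynomial interpolation gives (i).

If $G$ is constant on an unforced orbit segment, then $r_n$ is constant, and so is $x$. Thus $G(S_1(x,0))<G(x)$ for $x\notin K$. By \eqref{energy}, paths from $B_0$ with $I\le h$ stay in a compact set. By continuity there is $c>0$ such that a unit time step which starts in this set outside $B$, and has action at most $c$, lowers $G$ by at least $c$. At most $h/c$ steps have larger action, and together they raise $G$ by at most $2h$. This bounds $m$. \qed

\subsection{Continuity of the cost}

Let $\Pi$ be the space of $\R^d$-valued polynomials $\pi$ of degree at most $2n+2$ with $\pi(0)=0$. It has dimension $N$. On $[0,t]$ we identify $\pi$ with the forcing $(\pi(\cdot/t),0)$. Let $\Delta_t$ multiply $x^j$ by $t^{-j}$; this is the usual scaling for such chains \cite{DM}.

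\begin{lemma}\label{short}
There are invertible linear maps $M_x:\Pi\to X$, continuous in $x$, such that the derivative of $\pi\mapsto\Delta_tS_t(x,g+\pi)$ at $0$ is $M_x+O(t+\|g\|)$. This holds uniformly for bounded $x$ and $t,\|g\|\le1$. The same is true for $\hat S$.
\end{lemma}

\pf Let $v$ be the variation of the path in the direction $\pi$, and $\tilde v(\tau)=\Delta_tv(t\tau)$. The path stays within $O(t+\|g\|)$ of $x$. With the invertible matrices $B_j=\partial Y^j/\partial x^{j-1}(x)$, the linearized equation reads
\[
(\tilde v^0)'=\pi'+O(t)|\tilde v|,\qquad (\tilde v^j)'=B_j\tilde v^{j-1}+O(t+\|g\|)|\tilde v| .
\]
Gronwall's lemma gives the claim with $(M_x\pi)^j=B_j\cdots B_1\int_0^1(1-\tau)^j\pi'(\tau)\,d\tau/j!$. If $M_x\pi=0$, then $\pi'$ is orthogonal to all polynomials of degree at most $2n+1$, so $\pi=0$. \qed

\begin{lemma}\label{cont}
(i) If ${\rm dist}(x,K)+|x-y|$ is small enough, then $V(x,y)\le C(|x-y|^2+|\nabla G(x)|^2)$.

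(ii) The functions $V(a,\cdot)$, $a\in K$, are uniformly bounded and uniformly Lipschitz on bounded sets.
\end{lemma}

\pf Fix a small $t$. By Lemma \ref{short} and the inverse function theorem, $y=S_t(x,\pi)$ for some $\pi$ with $|\pi|\le C|y-S_t(x,0)|\le C(|x-y|+|\nabla G(x)|)$. This proves (i).

A path from $a$ to $y$ with action at most $h$ stays in a compact set depending only on $h$. By waiting at $a$, we may assume that it lasts at least one time unit. Its forcing varies by at most $C\sqrt{ht}$ on the final interval of length $t$. Applying Lemma \ref{short} there, with $t$ small in terms of $h$, gives $V(a,y')\le V(a,y)+C_h|y'-y|$ whenever $V(a,y)<h$ and $|y'-y|\le c_h$. Together with (i) and compactness this gives the uniform bound, and then the Lipschitz estimate. \qed

By the triangle inequality, $V$ is therefore continuous at every point of $K\times X$.

\section{Asymptotics of the stationary density}\label{asym}

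\subsection{The variational formula}

\begin{lemma}\label{sard}
If $f:K\to\R$ satisfies $|f(a)-f(b)|\le\bar V(a,b)$, then $f(K)$ has measure zero.
\end{lemma}

\pf We show by induction on $e$ that $f(K\cap\psi(O))$ is null for every smooth map $\psi$ from an open set $O\subset\R^e$ to $X$. The case $e=0$ is trivial, and $e=N$ gives the lemma. Let $\Gamma=(\nabla G)\circ\psi$. Its zeros of finite order lie in countably many hypersurfaces, to which the induction hypothesis applies.

Let $z,z'$ be zeros of infinite order in a fixed closed cube of $O$, with $|z-z'|\le\delta$. Then $|\Gamma|\le C\delta^{e+1}$ on the segment between them. Divide it into $m=\lceil\delta^{-e}\rceil$ equal parts. For small $\delta$, Lemma \ref{cont}(i) gives
\[
\bar V(\psi(z),\psi(z'))\le Cm\big(\delta^2/m^2+\delta^{2e+2}\big)\le C\delta^{e+2}.
\]
The cube is covered by $C\delta^{-e}$ sets of diameter $\delta$, so the image of these zeros has measure at most $C\delta^2$. \qed

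A {\em cut} is a partition of $K$ into nonempty compact sets $K',K''$ with $\bar V>0$ on $K'\times K''$. Put
\[
J_w(K',K'')=\min\{w(a)+V(a,b):a\in K',\ b\in K''\}.
\]
We call $w:K\to\R$ {\em balanced} if $w(b)\le w(a)+V(a,b)$ for all $a,b$, and $J_w(K',K'')=J_w(K'',K')$ for every cut.

\begin{lemma}\label{unique}
Two balanced functions differ by a constant.
\end{lemma}

\pf Lemma \ref{sard} applies to their difference $f=w-w'$. If $f$ is not constant, choose $t\notin f(K)$ between its extreme values. Then $K'=\{f<t\}$, $K''=\{f>t\}$ is a cut, and
\[
J_w(K',K'')<J_{w'}(K',K'')+t=J_{w'}(K'',K')+t<J_w(K'',K').
\]
This is a contradiction. \qed

\noindent{\em Proof of Theorem \ref{ratio}(i):} Deleting the arrow out of $b$ and adding $a\to b$ shows that $\cT_F(b)\le\cT_F(a)+V(a,b)$. Hence $W_F=\cT_F-\min\cT_F$ on $F$. Consider the Markov chain on $F$ with jump rates $e^{-V(a,b)/\eps}$. Its invariant weight at $a$ is proportional to the sum, over trees pointing towards $a$, of the products of the rates \cite[Ch.~6, Lemma 3.1]{FW}. The two stationary fluxes across a partition of $F$ are equal. Letting $\eps\to0$ gives the balance equation for $W_F$ on every partition of $F$.

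By Lemma \ref{cont}, the $W_F$ are precompact for locally uniform convergence. Let $w$ be a limit as ${\rm mesh}(F)\to0$. Then $\min w=0$ and
\begin{equation}\label{ext}
w(x)=\min_{a\in K}\big(w(a)+V(a,x)\big).
\end{equation}
Across a cut, $\bar V$ is bounded away from zero. So $F\cap K'$ and $F\cap K''$ become $\bar V$-dense in $K'$ and $K''$, and the balance equation passes to the limit. By Lemma \ref{unique} and \eqref{ext}, the limit is unique. The lower bound follows from \eqref{ext} and \eqref{energy}. \qed

\subsection{A Harnack inequality}

The next proof conditions the noise on all but finitely many directions, as in \cite{BL}.

\begin{lemma}\label{harnack}
Let $\rho$ be a stationary density and $\mu=\rho\,dx$.

(i) $\mu P_t\le\mu$ and $\rho>0$.

(ii) For each $x$ and all small $R$ and $\eps$, $\sup_{B(x,R/2)}\rho\le C_{x,R}\,\eps^{-N/2}\mu(B(x,R))$.

(iii) If $x_\eps\to x$ and $y_\eps\to y$, then $\limsup\eps\log(\rho_\eps(x_\eps)/\rho_\eps(y_\eps))\le V(x,y)$.
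\end{lemma}

\pf Let $g$ be the Brownian forcing. Since ${\rm div}\,Y=-2d\gamma$, the equation $L^*\rho=0$ makes $e^{2d\gamma t}\rho(\hat S_t(z,g))$ a nonnegative local martingale. Thus $\rho(z)\ge e^{2d\gamma t}E\rho(\hat S_t(z,g))$. The inverse of $S_t(\cdot,g)$ is $\hat S_t(\cdot,g(t-\cdot)-g(t))$, whose Jacobian is $e^{2d\gamma t}$. So the right side is the density of $\mu P_t$, and $\mu P_t\le\mu$.

On an interval of length $t$, write $g=g^\perp+\pi$, where $\pi$ is the $H^1$-orthogonal projection onto $\Pi$. Integration by parts shows that this projection is continuous in the supremum norm. The two parts are independent, and $\pi$ is Gaussian with covariance of order $\eps t$.

To prove (ii), let $m(R')=\sup_{B(x,R')}\rho$, $z\in B(x,R')$ and $R'+h\le R$. Stop the local martingale at $t=h^2$, or earlier if $|g|$ reaches $h/2$. Until then the path stays in $B(x,R'+h)$. Early stopping has probability at most $C\eps$. Given $g^\perp$, the set of $\pi$ with $\|g^\perp+\pi\|<h/2$ is convex. By Lemma \ref{short}, the map $\pi\mapsto\hat S_t(z,g^\perp+\pi)$ is injective on this set, with Jacobian bounded below by a constant times a power of $t$. A change of variables gives, for small $\eps$,
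\[
m(R')\le\tfrac12m(R'+h)+C\eps^{-N/2}h^{-C_0}\mu(B(x,R)).
\]
Iterate from $R'=R/2$ with steps $h_j=h_0\vartheta^j$, where $1/2<\vartheta^{C_0}<1$ and $\sum h_j=R/2$. This gives (ii).

For (iii), take a path $\phi$ of finite action from $x$ to $y$, with duration $t$ and forcing $g_0$. Make the decomposition above with $\Pi$ acting on a short final interval. By Lemma \ref{short}, $\pi\mapsto S_t(x,g_0^\perp+\pi)$ is a local diffeomorphism at $\pi_0$. Fix a small neighborhood $O$ of $\pi_0$. There are neighborhoods $O_x,O_y,O^\perp$ of $x,y,g_0^\perp$ such that, for $x'\in O_x$ and $g^\perp\in O^\perp$, the map $\pi\mapsto S_t(x',g^\perp+\pi)$ is a diffeomorphism with bounded Jacobian from $O$ onto a set containing $O_y$. Let $f_\eps$ be the density of $\pi$. From $\mu\ge\mu P_t$ we get
\[
\inf_{O_y}\rho\ge c\,\mu(O_x)\,P(g^\perp\in O^\perp)\inf_Of_\eps .
\]
The actions of $g_0^\perp$ and $\pi_0$ add up to $I(\phi)$. Given $h>0$, Schilder's theorem therefore bounds the product of the last two factors below by $e^{-(I(\phi)+h)/\eps}$, for small $O$ and $\eps$. With (ii) this proves (iii).

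At fixed temperatures, choose $x$ with $\rho(x)>0$ and a path with $u_n=0$. The same inequality gives $\rho(y)>0$. \qed

By (i), a nonzero finite measure solving $L^*\mu=0$ is invariant. There is at most one steady state, since distinct ergodic ones would be mutually singular.

\subsection{Balance of fluxes}

Fix $a_0\in K$ and normalize $\rho_\eps(a_0)=1$. Put $\mu=\rho_\eps\,dx$, $w_\eps=-\eps\log\rho_\eps$, and $w_*(x)=\liminf_{\eps\to0,\,x'\to x}w_\eps(x')$. By Lemma \ref{harnack}(iii), the $w_\eps$ are bounded on compact sets as $\eps\to0$.

\begin{lemma}\label{flux}
Let $B',B''$ be disjoint bounded open sets whose union $B$ contains $K$. For every integer $m\ge1$,
\[
\limsup\eps\log\int_{B''}P_m(x,B')\,\mu(dx)\le-\inf_{x\in\overline{B'},\,y\in\overline{B''}}\big(w_*(x)+V(x,y)\big).
\]
\end{lemma}

\pf Let $Q=\sum_{j\ge0}(P_1{\bf 1}_{B^c})^jP_1{\bf 1}_B$ be the kernel of first return to $B$ at integer times. Its mass may be less than one. Iterating $\mu\ge\mu{\bf 1}_BP_1+\mu{\bf 1}_{B^c}P_1$ gives $\mu{\bf 1}_BQ\le\mu$. Decomposing at the last visit to $B''$, and using $\mu P_j\le\mu$, we obtain
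\[
\frac1m\int_{B''}P_m(x,B')\,d\mu\le\int_{B''}Q(x,B')\,d\mu\le\int_{B'}\big(1-Q(x,B')\big)\,d\mu .
\]
For any $m'$, the last integrand is at most the probability that $x(1),\dots,x(m')$ either meet $\overline{B''}$ or all avoid $B$. Both events are closed. On the first, the action is at least $\inf_{y\in\overline{B''}}V(x,y)$. On the second it is as large as we wish, by Lemma \ref{diss}(ii). Bound the integral by the volume of $B'$ times the supremum of $\rho_\eps(1-Q(\cdot,B'))$, and apply the sample path upper bound along nearly maximizing points. \qed

\noindent{\em Proof of Theorem \ref{ratio}(ii):} Take a subsequence along which $w_\eps$ converges on a countable dense subset of $K$. By Lemmas \ref{harnack}(iii) and \ref{cont}(i), there is a continuous $w$ on $K$ with $w_\eps(x_\eps)\to w(a)$ whenever $x_\eps\to a\in K$. It satisfies $w(b)\le w(a)+V(a,b)$. Extend it to $X$ by \eqref{ext}. Lemma \ref{harnack}(iii) gives $\limsup w_\eps(y_\eps)\le w(y)$ whenever $y_\eps\to y$.

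For the converse let $y\notin K$, and let $B'$ be a small neighborhood of $K$. By Lemma \ref{diss}(ii), there are $m$ and an arbitrarily small ball $B''$ about $y$ with $S_m(\overline{B''},0)\subset B'$. Then $P_m(\cdot,B')\to1$ uniformly on $B''$, so Lemma \ref{flux} bounds $\mu(B'')$. As $B'$ and $B''$ shrink, the infimum in that lemma tends to $w(y)$. Lemma \ref{harnack}(ii) gives $w_*(y)\ge w(y)$. Hence $w_\eps\to w$ locally uniformly.

Now let $B',B''$ be small neighborhoods of the two parts of a cut, and let $a\in K'$, $b\in K''$. A path $\phi$ from $b$ to $a$ can be given an integer duration $m$ at no cost. By the sample path lower bound, the left side in Lemma \ref{flux} is at least $-w(b)-I(\phi)$. Shrinking the neighborhoods gives $J_w(K'',K')\ge J_w(K',K'')$. By symmetry $w$ is balanced. Thus $w=W-W(a_0)$ for every such subsequence. \qed

\section{Hitting times and normalization}\label{hit}

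\subsection{Reduction to a hitting time estimate}

We shall prove that $G\to\infty$ and that the following holds.
\begin{itemize}
\item {\bf R} For each $T_0$ there is $E_0$ such that the hitting time $\tau$ of $\{G\le E_0\}$ has $E_x\tau$ bounded, uniformly for $x$ in bounded sets and $T_1,T_n\in[0,T_0]$.
\end{itemize}

\begin{proposition}\label{norm}
If $G\to\infty$ and {\bf K2} and {\bf R} hold, then so do the conclusions of Theorem \ref{full}.
\end{proposition}

\pf At zero temperature {\bf R} gives $K\subset\{G\le E_0\}$, hence {\bf K0}. Let $E\ge E_0+1$ and $D_E=\{|G-E|\le1\}$. Consider the successive excursions which begin on $\{G=E\}$ and end on $\{G=E-1\}$. By {\bf R}, each has conditional mean duration at most $C$. During its first unit of time, each spends a mean time at least $c>0$ in $D_E$, because the forcing stays small with probability bounded below. The strong Markov property gives
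\begin{equation}\label{cyc}
E_x\int_0^t{\bf 1}_{\{G>E\}}\le E_x(\tau\wedge t)+C_E\,E_x\int_0^{t+1}{\bf 1}_{D_E},
\end{equation}
where $C_E$ does not depend on $T_1,T_n\le T_0$. So the time averages of $P_t(x,\cdot)$ have a nonzero vague limit point. It is finite and solves $L^*\mu=0$, and thus yields the unique steady state.

Integrate \eqref{cyc} against $\mu_\eps$, divide by $t$ and let $t\to\infty$. This gives $\mu_\eps(G>E)\le C_E\,\mu_\eps(D_E)$. In particular $\mu_\eps(G\le E+1)\ge(1+C_E)^{-1}$. Since $\min W=0$, Theorem \ref{ratio} now gives $-\eps\log\rho_\eps\to W$. It follows that $\limsup\eps\log\mu_\eps(G>E)\le-\min_{D_E}W$, which tends to $-\infty$ as $E\to\infty$. These two facts imply the large deviation bounds. \qed

\begin{remark}\label{k1}{\rm
{\bf R} implies the hitting time bound in {\bf K1}. Indeed, from $\{G\le E_0\}$ the process enters a given neighborhood of $K$ within a fixed time, without leaving $\{G<E_0+1\}$, whenever the forcing is small. This has probability bounded below, and {\bf R} allows the attempt to be repeated.}
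\end{remark}

Under {\bf P} and {\bf K2}, let $k$ and $\ell$ be the degrees of $U^{(1)}$ and $U^{(2)}$. Convexity, and the growth of $\Phi$ on the diagonal $q_1=\dots=q_n$, show that both are even and at least $2$, with positive leading coefficients. If $k\le\ell$, then {\bf H} holds. For $k=\ell=2$ this is because a quadratic polynomial tending to infinity has a positive definite leading part. It remains to prove {\bf R} under {\bf H}, and under {\bf P} with $k\ge\ell+2$. We write $z_i=q_i-q_{i+1}$.

\subsection{Dominant coupling}

Assume {\bf H}. Then
\begin{equation}\label{coer}
\Phi(q)\ge c|q|^k+c|z|^\ell-C .
\end{equation}
For $k=\ell$ this is immediate. For $k<\ell$, use $U^{(2)}(z_i)\ge c|z_i|^\ell-C$ and $\sum_iU_i(q_i)\ge c|q_1|^k-C(1+|z|^k)$. The latter follows by treating separately the case where $|z|/|q_1|$ is small.

Since $LG=\gamma d(T_1+T_n)-\gamma\lambda^{-2}|s|^2$, the next lemma gives $P_1G\le G-1$ outside a compact set. Hence $E_x\tau\le G(x)-\min G$, which proves {\bf R}.

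\begin{lemma}
$E_x\int_0^1|s|^2dt\to\infty$ as $G(x)\to\infty$, uniformly in $T_1,T_n\le T_0$.
\end{lemma}

\pf Suppose it stays bounded along a sequence with $E=G(x)\to\infty$. The martingale part of $G(x(t))$ has bracket at most $C\int|s|^2$. So for each term of the sequence we can choose a path on which $\int_0^1|s|^2$, $\|g\|$ and $\sup_{[0,1]}|G-E|$ are at most a fixed constant. Put $q_*=r_1(0)/\lambda^2$. Then $\lambda^2(q_1-q_*)=g_1-s_1-\gamma\int_0^ts_1$ is bounded in $L^2$. With $A=E^{1/\ell}$ and $A'=E^{1/k}$, \eqref{coer} gives $|z|\le CA$ and $|q|\le CA'$.

Suppose $k<\ell$. Along a subsequence, all $q_i/A'$ converge in $L^2$ to one constant $y$. Test the equation $\sum\ddot q_i=-\sum\nabla U_i(q_i)+s_1+s_n$ against $\psi\in C_c^\infty(0,1)$ with $\int\psi=1$. The left side becomes $\int\psi''\sum(q_i-q_*)=O(A)$. Dividing by $A'^{\,k-1}$ gives $\sum\nabla U_i^\infty(y)=0$, so $y=0$ by Euler's identity. Thus $q/A'\to0$ in $L^2$.

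In both cases, choose an interval of length $A^{1-\ell/2}$ on which the mean of $|s|^2+|q_1-q_*|^2$ is bounded. If $k<\ell$, require also that the mean of $|q/A'|^2$ tend to zero. Rescale the interval to $[0,1]$. Set $Q_i=q_i/A$ if $k=\ell$, and $Q_i=(q_i-q_*)/A$ if $k<\ell$. Then $Q$, $Q'$ and $Q''$ are bounded. A $C^1$ limit satisfies
\[
Q''=-\nabla\Phi^\infty(Q),\qquad \tfrac12|Q'|^2+\Phi^\infty(Q)=1,
\]
where $\Phi^\infty=\sum U^\infty(Q_i-Q_{i+1})+{\bf 1}_{k=\ell}\sum U_i^\infty(Q_i)$. Moreover $Q_1$ is constant. As $\nabla U^\infty$ is injective, $Q_2,\dots,Q_n$ are constant in turn. So $Q$ is a critical point of the homogeneous function $\Phi^\infty$ and has energy zero, a contradiction. \qed

\subsection{Dominant pinning: the Lyapunov function}

Assume {\bf P} with $k\ge\ell+2$. By {\bf K2}, $(U^{(2)})''(z)\asymp\langle z\rangle^{\ell-2}$, where $\langle z\rangle=(1+|z|^2)^{1/2}$. Let $a_kq^k$ be the leading term of $U^{(1)}$, and $H_0=\sum_i(p_i^2/2+a_kq_i^k)$. Let $(J_i,\theta_i)$ be action-angle variables for $H_0$, with frequencies $\omega_i=\partial H_0/\partial J_i$. By homogeneity, with $\kappa=2/(k-2)\le1$,
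\[
q_i=\omega_i^\kappa\,{\sf q}(\theta_i),\qquad p_i=\omega_i^{1+\kappa}{\sf q}'(\theta_i),\qquad J_i=c\,\omega_i^{1+2\kappa},
\]
for a smooth nonconstant periodic function ${\sf q}$.

For large $A$, the variables {\em at scale $A$} are $(A^{-k/2}p,q/A,r/A)$. We denote them again by $(p,q,r)$. With $\Omega=A^{k/2-1}\ge A$, the function $\cG=A^{-k}G$ becomes
\[
\cG=H_0+A^{-1}P_A(q)+\Omega^{-2}\sum_b\Big(\frac{r_b^2}{2\lambda^2}-r_bq_b\Big),
\]
where the polynomial $P_A$ has bounded coefficients. The generator is $L=\Omega\cX+\cD$, with
\[
\cX=\{\cdot,\cG\},\qquad \cD=\gamma\sum_b\big[(\lambda^2q_b-r_b)\partial_{r_b}+\lambda^2T_bA^{-2}\partial_{r_b}^2\big].
\]

The function $H_0$ is convex in $J$. For $\alpha\in[0,\infty)^n$, let $F_\alpha=\alpha\cdot J+{\rm const}$ be its tangent plane at $\omega=\alpha$. Then $H_0-F_\alpha=c\sum_i\int_{\alpha_i}^{\omega_i}(t-\alpha_i)t^{2\kappa}dt$, so on bounded sets
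\begin{equation}\label{convex}
c|\omega-\alpha|^4\le H_0-F_\alpha\le C|\omega-\alpha|^2 .
\end{equation}
We shall correct suitable $F_\alpha$ so that they decrease in the mean near $\omega=\alpha$, and then take a smooth version of their maximum.

Fix $M=4k(n+1)$ and $\delta=(20M(3M+n)^n)^{-1}$. A {\em label} at scale $A$ is a pair $(\alpha,\zeta)$ with $\alpha\in[0,\infty)^n$, $\frac12\le|\alpha|\le2^{k+1}$, $\zeta\le A^{-\delta}$ and $\nu:=\zeta^M\ge A^{-1/20}$, such that
\begin{equation}\label{gap}
l\cdot\alpha=0\quad\hbox{or}\quad|l\cdot\alpha|\ge\zeta\qquad\hbox{for all } l\in{\bf Z}^n,\ |l|\le A^\delta .
\end{equation}

\begin{lemma}\label{cover}
For large $A$ there is a family of at most $CA^n$ labels such that each $\omega\in[0,\infty)^n$ with $1\le|\omega|\le2^k$ satisfies $|\omega-\alpha|\le2\nu^3$ for one of them.
\end{lemma}

\pf It suffices to find a label within $\nu^3$ of each point $\omega$ of an $A^{-1}$-net. Let $t_0=A^{-\delta}$ and $t_{j+1}=t_j^{3M+n}$. Let $E_j$ be the span of the integer vectors with $|l|\le A^\delta$ and $|l\cdot\omega|\le2t_j$. These spaces decrease, so $E_j=E_{j+1}$ for some $j\le n$. Put $\zeta=t_j$, and let $\alpha$ be the projection of $\omega$ onto $E_j^\perp$.

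Choose a basis of $E_{j+1}$ among its defining vectors. Its Gram determinant is at least one, so $|\omega-\alpha|\le CA^{\delta(n-1)}t_{j+1}\le\nu^3$. If $|l|\le A^\delta$ and $l\notin E_j$, then $|l\cdot\alpha|\ge2\zeta-A^\delta\nu^3\ge\zeta$. This proves \eqref{gap}. Taking coordinate vectors for $l$ also shows that $\alpha_i\ge0$. \qed

\begin{proposition}\label{local}
Fix $R$ and $T_0$. For large $A$, every label, and $T_1,T_n\le T_0$, there are a smooth function $F$ and a function $m$, with $A^{-kn}\le m\le2$, on the zone $\{\max_i|\omega_i-\alpha_i|<2\nu,\ |r|<2R\}$ such that
\[
|F-F_\alpha|\le CA^{-1/2},\qquad LF\le-c\,\zeta^{4n}\Omega^{-2}m^2,\qquad|\nabla_rF|\le C\Omega^{-2}m .
\]
The constants do not depend on $A$, the label or the temperatures.
\end{proposition}

We prove this in the next subsection.

\medskip\noindent{\em Proof of {\bf R}:} In the original variables put $\cH=H_0^{1/k}$. On a zone at scale $A$ we have $\cH\asymp A$. There is $C_1\ge1$ such that, for $0<c_0\le1$,
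\begin{equation}\label{rr}
Le^{c_0\langle r\rangle}\le c_0\gamma\big(C_1(1+\cH)-|r|\big)e^{c_0\langle r\rangle}.
\end{equation}
Take $c_0=1/C_1$, and choose $R$ so that $c_0RA\ge3\cH$ on all zones at scale $A$. For each large dyadic $A$ and each label of Lemma \ref{cover}, put $e_\alpha=\exp(A(F+\nu^5)^{1/k})$. Proposition \ref{local} gives
\[
Le_\alpha\le\big(-cA\zeta^{4n}\Omega^{-2}+C\Omega^{-4}\big)m^2e_\alpha\le-A^{-C}e_\alpha .
\]
On the zone, $e_\alpha\le e^{2\cH}$. Moreover \eqref{convex} gives
\[
e_\alpha\le e^{\cH}\ \hbox{ if }\max_i|\omega_i-\alpha_i|\ge\nu,\qquad
e_\alpha\ge e^{\cH+\sqrt\cH}\ \hbox{ if }|\omega-\alpha|\le2\nu^3 .
\]
Let $\chi_\alpha$ be a product of cutoffs in $\omega$ and $r$, supported in the zone and equal to one where $\max_i|\omega_i-\alpha_i|\le\nu$ and $|r|\le R$ at scale $A$. Its first two derivatives can be bounded by a power of $A$. In the original variables define the locally finite sum
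\[
\Lambda=e^{c_0\langle r\rangle}+\sum_{A,\alpha}\chi_\alpha e_\alpha .
\]
Let $|x|$ be large. If $c_0|r|\ge3\cH$, the term \eqref{rr} is at most $-e^{c_0|r|}$. The other terms of $L\Lambda$ add up to at most $C(1+\cH)^Ce^{2\cH}$.

If $c_0|r|<3\cH$, the cutoffs in $r$ are inactive, and the positive terms of $L\Lambda$ add up to at most $\cH^Ce^{\cH}$. At some dyadic scale $1\le|\omega|\le2^k$, so one label contributes at most $-\cH^{-C}e^{\cH+\sqrt\cH}$.

In both cases $L\Lambda\le-1$. Dynkin's formula gives $E_x\tau\le\Lambda(x)$, and $\Lambda$ is locally bounded uniformly in the temperatures. \qed

\subsection{Dominant pinning: averaging in a zone}

\noindent{\em Proof of Proposition \ref{local}:}

\step{Step 1. Coordinates.} Call site $i$ {\em fast} if $\alpha_i>0$, in which case $\alpha_i\ge\zeta$, and {\em slow} otherwise. As coordinates use $r$, the pairs $(\theta_i,y_i)$ with $y_i=(\omega_i-\alpha_i)/\nu$ at fast sites, and $(\nu^{-\kappa}q_i,\nu^{-1-\kappa}p_i)$ at slow sites. The zone is a fixed bounded domain in these coordinates. We start on a slightly larger one, since we shall make finitely many displacements of size $o(1)$.

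In this proof $f=O(c)$ means that $f$ and each of its derivatives in these coordinates are bounded by a constant times $c$. Thus $q_i=O(1)$, and $q_i=O(\nu^\kappa)$ at slow sites. The Poisson bracket has coefficients $O(\nu^{-3})$, independent of $\theta$. Further,
\[
\{\cdot,F_\alpha\}=\partial_\alpha:=\sum\alpha_i\partial_{\theta_i},\qquad \{\cdot,H_0\}=\partial_\alpha+\nu Z_0,
\]
where $Z_0$ is a fixed vector field independent of $\theta$. We write $f\equiv f'$ if $f-f'=O(A^{-N_*})$, where $N_*$ can be made as large as we wish by taking enough terms in the finite expansions below. All orders are fixed before $A\to\infty$.

The closure of the flow of $\partial_\alpha$ is a torus of translations. Invariance refers to this torus, $\bar f$ is the average over it, and $\tilde f=f-\bar f$. Choose a real odd $\psi\in L^1(\R)$ with $\int\psi(t)e^{i\xi t}dt=1/(i\xi)$ for $|\xi|\ge1$. It exists because functions in $H^1(\R)$ have integrable Fourier transforms. Put
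\[
\cI f=\int\psi(\zeta t)f(\theta+t\alpha)\,dt .
\]
This operator annihilates invariant functions, commutes with invariant vector fields, and costs a factor $C/\zeta$. If $f=O(1)$, its Fourier modes with $|l|>A^\delta$ are negligible, so \eqref{gap} gives $\partial_\alpha\cI f\equiv\tilde f$. For an invariant vector field $Z=O(1)$, a long finite sum $\cR=\sum_{j\ge0}(-\nu\cI Z)^j\cI$ therefore satisfies
\begin{equation}\label{inv}
(\partial_\alpha+\nu Z)\cR f=\cR(\partial_\alpha+\nu Z)f\equiv\tilde f,\qquad\overline{\cR f}=0,\qquad\cR\bar f=0 .
\end{equation}

\step{Step 2. Normal form.} Treat $r$ as a parameter. Suppose $\cG=H_0+G_1+f$, where $G_1=O(A^{-1})$ is invariant and $f=O(c)$ with $c\le A^{-1}$. Compose with the time-one Hamiltonian flow of $\chi=\cR f=O(c/\zeta)$, where $\cR$ is built from $Z_0$. Since $\{H_0,\chi\}\equiv-\tilde f$, this adds $\bar f$ to $G_1$. Up to negligible terms, the new remainder is $O(cA^{-1}\nu^{-4})=O(cA^{-1/2})$. After finitely many steps we have symplectic maps $\Psi_r={\rm id}+O(A^{-1/2})$ with $\cG\circ\Psi_r\equiv H_0+G_1$.

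From now on $\cG$, $q_i$ and $L$ are pulled back by $\Psi_r$, while $F_\alpha$ is the same function of the new coordinates as before. Then $\cX\equiv\partial_\alpha+\nu Z$ with an invariant $Z=O(1)$, and $\cR$ refers to this $Z$.

The derivative of a Hamiltonian flow with respect to a parameter is a Hamiltonian vector field. Up to sign, its generator is the integral of $\partial_{r_b}\chi$ along the flow. Hence, in $\cD$, the old derivative $\partial_{r_b}$ becomes
\[
\nabla_b=\partial_{r_b}+\{\cdot,B_b\},\qquad B_b=O(A^{-1}/\zeta).
\]
Applying $\nabla_b$ to $\cG$ gives $\partial_{r_b}\cG-\cX B_b=\Omega^{-2}(r_b/\lambda^2-q_b)$. Now apply $\cR$, and use $\nabla_bF_\alpha=-\partial_\alpha B_b$. We obtain
\begin{equation}\label{conn}
\tilde B_b\equiv\Omega^{-2}\cR\tilde q_b,\qquad \Omega^2\nabla_bF_\alpha\equiv-\tilde q_b+\nu Z\cR\tilde q_b .
\end{equation}

\step{Step 3. Weights.} The stiffness of the bonds varies within a zone, so we need weighted bounds. Let $A_1=1$ if $\ell=2$ and $A_1=A$ otherwise. In both cases $A_1\le\Omega/A$. For a positive invariant function $m$, write $f\prec m$ if $|D_1\cdots D_jf|\le C_jm$ for all $j\ge0$, whenever each $D_i$ is either $\nu^{1/2}Z$ or $A_1^{-1}$ times a coordinate derivative. These bounds multiply under products, and $f=O(c)$ implies $f\prec c$. If $f\prec m$, then
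\begin{equation}\label{rules}
\bar f\prec m,\quad \cI f,\cR f\prec m/\zeta,\quad \nu Z\cR f\prec\nu^{1/k}m,\quad(\cR-\cI)f\prec\nu^{1/k}m/\zeta,
\end{equation}
because $\nu^{1/2}/\zeta\le\nu^{1/k}$. Fix an integer $j_*\ge2/(\delta M)$, so that $A\nu^{j_*/2}\le1$. Define
\[
w_i=1+A\sum_{0\le j<j_*}|(\nu^{1/2}Z)^j\bar z_i|\le CA,\qquad\beta_i=\Omega^{-2}(U^{(2)})''(A\bar z_i).
\]
If $\ell>2$, then $A\bar z_i\prec w_i$. So in all cases $\beta_i\prec\Omega^{-2}w_i^{\ell-2}$.

Let $\Theta_t$, $0\le t\le1$, be the flow of $\nu^{1/2}Z$. As a function of $t$, $A\bar z_i\circ\Theta_t$ differs by a bounded amount in $C^{j_*}$ from its Taylor polynomial of degree $j_*-1$. Hence $w_i\circ\Theta_t\asymp w_i$. Composition with $\Theta_t$ therefore preserves the bounds $\prec$ for all weights used below. A polynomial of bounded degree and norm one exceeds a constant $c>0$ in modulus outside a subset of $[0,1]$ of measure $1/(2n)$. Consequently, on a set of $t$ of measure at least $1/2$,
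\begin{equation}\label{stiff}
\beta_i\circ\Theta_t\ge c\,\Omega^{-2}w_i^{\ell-2}\quad\hbox{for all }i .
\end{equation}

\step{Step 4. The fast oscillation reaches the boundary.} Let $j$ be the first fast site, and $q_j^0=\omega_j^\kappa{\sf q}(\theta_j)$, so that $q_j=q_j^0+O(A^{-1/2})$. If $j=1$, put $m_1=1$. Otherwise put
\[
m_{j-1}=\zeta^{-2}A^{\ell-k},\qquad m_i=\zeta^{-2}\Omega^{-2}w_i^{\ell-2}m_{i+1}\quad(i<j-1).
\]
Then $A^{-kn}\le m_1\le\dots\le m_{j-1}\le1$. We claim that
\begin{equation}\label{reach}
\tilde q_1\prec m_1,\qquad\int_0^1\overline{\tilde q_1^{\,2}}\circ\Theta_t\,dt\ge c\,\zeta^{4n}m_1^2 .
\end{equation}
For $j=1$ this follows from the formula for $q_1^0$. Let $j>1$, and let ${\sf f}(z)=A^{1-k}(U^{(2)})'(Az)$. For $i<j$, apply $\cR^2$ to Newton's equation $\cX^2q_i=-\partial\cG/\partial q_i$. The pinning force at $q_i$ differs from its invariant value at $\bar q_i$ by $O(\nu^2)\tilde q_i$, since $q_i=O(\nu^\kappa)$. Therefore
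\begin{equation}\label{newton}
\tilde q_i\equiv\cR^2\big[O(\nu^2)\tilde q_i+{\sf f}(z_{i-1})-{\sf f}(z_i)\big],
\end{equation}
where terms with index $0$ are absent. Since ${\sf f}(z_i)=O(A^{\ell-k})$ and $\nu^2/\zeta^2\le\nu$, iteration gives $\tilde q_i=O(\zeta^{-2}A^{\ell-k})$. For $i<j-1$ it follows that $A\tilde z_i=O(A^{-1/2})$. Taylor's formula then gives
\[
{\sf f}(z_i)-{\sf f}(\bar z_i)=\beta_i'\tilde z_i,\qquad\beta_i'=O(\nu^2),\qquad\beta_i'-\beta_i\prec A^{-1/2}\Omega^{-2}w_i^{\ell-2}.
\]
So \eqref{newton} becomes
\[
\tilde q_i\equiv\cR^2\big[h_i+O(\nu^2)\tilde q_i+O(\nu^2)\tilde q_{i-1}\big],
\]
where $h_i=\beta_i'\tilde q_{i+1}$ for $i<j-1$, and
\[
h_{j-1}=-{\sf f}(z_{j-1})=A^{\ell-k}\big[c_\ell(q_j^0)^{\ell-1}+O(\nu^\kappa)\big],\qquad c_\ell>0 .
\]
Suppose $\tilde q_i\prec\Gamma m_i$ for all $i<j$; this is true with $\Gamma=A^{kn}$. Descending from $i=j-1$ to $i=1$, we obtain $\tilde q_i\prec(1+\nu\Gamma)m_i$. Finitely many repetitions give $\tilde q_i\prec m_i$. One more descent, using \eqref{rules}, gives
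\[
\tilde q_1-c_\ell A^{\ell-k}\beta_1\cdots\beta_{j-2}\,\cI^{2j-2}\big[(q_j^0)^{\ell-1}\big]\prec\nu^{1/k}m_1 .
\]
Fix $l\ne0$ such that the $l$-th Fourier coefficient of ${\sf q}^{\ell-1}$ is nonzero. The operator $\cI$ multiplies $e^{il\theta_j}$ by $(il\alpha_j)^{-1}$, whose modulus is bounded below. Also $\omega_j^{\kappa(\ell-1)}\ge c\zeta^2$. So the square of $\cI^{2j-2}[(q_j^0)^{\ell-1}]$ has torus average at least $c\zeta^4$. By \eqref{stiff}, the integral in \eqref{reach} is at least $(c\zeta^{4j}-C\nu^{2/k})m_1^2$. As $\nu^{1/k}=\zeta^{4n+4}$, this proves \eqref{reach}.

The same argument from the right end gives a weight $m'$ for $\tilde q_n$. Put $m=m_1+m'$.

\step{Step 5. Correctors.} Let $\cB(c)$ be the class of $f$ with $f\prec cm$ and $\bar f\prec cm^2$. It is preserved by multiplication by any $e=O(1)$ with $\tilde e\prec m$, because $\overline{ef}=\bar e\bar f+\overline{\tilde e\tilde f}$. By \eqref{conn} and \eqref{reach}, the functions $\lambda^2q_b-r_b$ and the coefficients of $\nabla_b$ are such multipliers. Hence $\nabla_b$ and $\cD$ map $\cB(c)$ to $\cB(A_1c)$. Equations \eqref{conn} and \eqref{rules} now give $\Omega^2LF_\alpha\equiv f_0$, where $f_0=O(1)$, $f_0\in\cB(1)$ and
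\begin{equation}\label{mean}
\bar f_0+\gamma\lambda^2\sum_b\overline{\tilde q_b^{\,2}}\prec\nu^{1/k}m^2 .
\end{equation}
Set $v_i=-\Omega^{-1}\cR f_i$ and $f_{i+1}=\cD v_i$. By \eqref{inv}, $Lv_i\equiv-\tilde f_i+f_{i+1}$. Since $A_1/(\Omega\zeta)\le A^{-1/2}$, we have $f_i\in\cB(A^{-i/2})$. Finally set
\[
v_*=\Omega^{-1}\nu^{-1/2}\int_0^1(1-t)\,\bar f_0\circ\Theta_t\,dt .
\]
This function is invariant. It satisfies $\Omega\cX v_*\equiv\int_0^1\bar f_0\circ\Theta_t\,dt-\bar f_0$ and $\cD v_*\prec A^{-1/2}m^2$. For $F=F_\alpha+\Omega^{-2}(v_*+v_0+\dots+v_{2kn})$ we obtain
\[
\Omega^2LF\le\int_0^1\bar f_0\circ\Theta_t\,dt+CA^{-1/2}m^2\le-c\,\zeta^{4n}m^2,
\]
by \eqref{mean} and \eqref{reach}. The same estimates give $|\nabla_bF|\le C\Omega^{-2}m$. Composing $F$ with $\Psi_r^{-1}$ proves Proposition \ref{local}, and with it Theorem \ref{full}. \qed

\section{Bounds on the rate function}\label{rate}

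\noindent{\em Proof of Theorem \ref{onewell}:} We first show that $f=V(\cdot,a_0)$ vanishes on $K$. Otherwise Lemma \ref{sard} gives $t>0$ such that $K'=\{f<t\}$, $K''=\{f>t\}$ is a cut. Then $V(b,a)\ge f(b)-f(a)\ge c>0$ for $b\in K''$ and $a\in K'$.

Let $E=\min_{K''}G$. The set $K''\cap\{G\le E\}$ is closed and nonempty, and it does not contain $a_0$. Since $\{G\le E\}$ is connected, there are noncritical points $y_j\to b\in K''$ with $G(y_j)\le E$. By Lemma \ref{diss}, the orbit of $y_j$ accumulates at some $a_j\in K$, and $G(a_j)<E$. So $a_j\in K'$, while Lemma \ref{cont} gives $V(b,a_j)\le V(b,y_j)\to0$. This is a contradiction.

Now let $w=V(a_0,\cdot)$. For a cut with $a_0\in K'$, both fluxes equal $\min_{K''}w$. So $w$ is balanced, and $w=W$. The lower bound in \eqref{bound} follows from \eqref{energy}. Theorem \ref{ratio}, applied to $\rho_\eps=e^{-G/\eps}$, gives $W^{(0)}=G-\min G$. The upper bound then follows from $V^{(\eta)}\le V^{(0)}/(1-|\eta|)$. \qed

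\begin{remark}{\rm
In \cite{RT1}, \eqref{bound} is deduced from a comparison of the actions. That comparison does not pass through the subtraction of $\min\cT_F$. If $F$ has mesh zero, it yields \eqref{bound} only up to the additive error $2|\eta|(1-\eta^2)^{-1}\min\cT_F^{(0)}$.}
\end{remark}

\noindent{\em Proof of Theorem \ref{examples}(i):} We use a wide well, which feels both reservoirs, and a deeper narrow one, which feels almost only the hot reservoir. The parameters $D>3/4$, $\omega$ large, $\delta$ small and $R$ large are chosen in this order. Let $\varphi$ be smooth, with
\[
\varphi(q)=\tfrac34q(q+2)\ \ (q\le-\delta),\qquad\varphi(q)=D\omega q(\omega q-2)\ \ (q\ge\delta).
\]
Let its only critical point in $[-\delta,\delta]$ be a maximum $\varphi(0)=0$. Put
\[
U_1(q)=U_2(q)=\varphi(q)-\tfrac14q^2+(\tfrac12R-\tfrac34)q,\qquad
U^{(2)}(z)=\tfrac12z^2-(\tfrac32R-\tfrac34)z .
\]
Conditions {\bf K2} and {\bf H} hold, with $k=\ell=2$. Let $y=q_2+R$ and $v(q)=\varphi(q)-\frac34q(q+2)$. Dropping a constant,
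\[
\Phi=\varphi(q_1)+(y-q_1/2)^2+v(q_2).
\]
Both $v$ and $v'$ are bounded below. At a critical point this gives $y\ge2q_1-C$ and $q_1\ge2y-C$, so $y\le C$. On each sublevel set of $G$, $y$ is also bounded independently of $R$. For large $R$ we thus have $v(q_2)=0$ on $K$ and on any prescribed sublevel set. By \eqref{energy} we may ignore $v$ below.

So $K=\{a,b,c\}$, with $q_1=1/\omega,-1,0$ and $G=-D,-3/4,0$ respectively. By Remark \ref{k1}, {\bf K1} holds. Points near $c$ with $G<0$ flow to $a$ or $b$ according to the sign of $q_1$, so $V(c,a)=V(c,b)=0$. The tree formula gives
\[
\cT_K(a)=V(b,a),\qquad\cT_K(b)=V(a,b),\qquad\cT_K(c)\ge V(a,b)+V(b,a).
\]
By \eqref{energy}, $V(b,x)>0$ for $x\ne b$. It therefore suffices to show $V(a,b)<V(b,a)$.

A path from $b$ obeys linear equations until $q_1=-\delta$. Until then
\[
q_1+1=\sqrt{1+\eta}\,k_1*u_1+\sqrt{1-\eta}\,k_2*u_2,
\]
with kernels $k_1,k_2\in L^2(0,\infty)$ independent of our parameters. The sum $\|k_1\|^2+\|k_2\|^2$ is the Gibbs variance of $q_1$ in this linear system at unit temperature, namely $2/3$. Also $k_2\ne0$, since $k_2^{(4)}(0)\ne0$. Hence $(1+\eta)\|k_1\|^2+(1-\eta)\|k_2\|^2=2\vartheta/3$ with $\vartheta<1+\eta$. The Cauchy--Schwarz inequality gives
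\begin{equation}\label{ba}
V(b,a)\ge3(1-\delta)^2/(4\vartheta).
\end{equation}
Fix $D$ with $3/4<D<3(1+\eta)/(4\vartheta)$.

Take an unforced orbit which starts near $c$, with $G<0$ and $q_1>0$. It converges to $a$ and dissipates the heats $Q_i=\gamma\lambda^{-2}\int_0^\infty s_i^2$, with $Q_1+Q_2\le D$. Reversing time and momenta, as in \cite{RT1}, gives a controlled path of action $Q_1/(1+\eta)+Q_2/(1-\eta)$. At the last time when $q_1=\delta$, the orbit is within $O(\sqrt\delta)$ of $c$ and has dissipated $O(\delta)$. Afterwards it follows the linear equations of the narrow well. By Lemma \ref{cont}(i),
\begin{equation}\label{ab}
\limsup_{\delta\to0}V(a,b)\le\frac D{1+\eta}+\frac{Q_2^0}{1-\eta},
\end{equation}
where $Q_2^0$ belongs to the linear orbit starting at $c$. With $m(z)=z^2+\lambda^2z/(z+\gamma)$, the Laplace transforms along that orbit are
\[
\hat s_2=\frac{\hat s_1}{m+2},\qquad
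\hat s_1=-\frac{\lambda^2}{z+\gamma}\cdot\frac{2D\omega}{m+2D\omega^2+\frac12-(m+2)^{-1}} .
\]
On the imaginary axis, $m+2$ has no zero and tends to infinity. There $\hat s_1\to0$ locally uniformly as $\omega\to\infty$, and its $L^2$ norm is bounded because the total heat is $D$. By Plancherel's theorem $Q_2^0\to0$. For large $\omega$ and small $\delta$, \eqref{ba} and \eqref{ab} give $V(a,b)<V(b,a)$. \qed

\section{Escape of mass at low temperature}\label{escape}

\noindent{\em Proof of Theorem \ref{examples}(ii):} We place the chain in a twisted valley, which turns a thermal torque into a force along its axis. Write $q_i=(y_i,z_i)\in\R^2\times\R$ and take $\lambda=\gamma$. Let $U^{(2)}(y,z)=\frac12|y|^2+\frac12(z-\pi/2)^2$, and $U_1=U_2=U$ with
\[
U(y,z)=\frac{|y|^2}2+\frac\beta2\chi\Big(\frac y{\delta(z)}\Big)\,y\cdot\Sigma(z)y+\kappa^2\int_0^z\delta^2\psi,\qquad
\Sigma(z)=\begin{pmatrix}\cos z&\sin z\\ \sin z&-\cos z\end{pmatrix}.
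\]
Here $\chi$ is a radial cutoff, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. The smooth odd function $\psi$ has $\psi'>0$ on $(-4,4)$ and equals $1$ on $[4,\infty)$. The smooth even function $\delta>0$ equals $1$ on $[-4,4]$ and satisfies $-\delta/4\le z\delta'\le0$. We choose $\gamma$ large, then $\beta$ small, then $\kappa$ small, and finally $\delta$.

Since $\delta^2\ge c\langle z\rangle^{-1/2}$, $e^{-G/T}$ is integrable. For small $\beta$, $y\cdot\nabla_y\Phi\ge|y|^2/2$, so $y=0$ on $K$. The remaining equations force $z_1z_2\le0$ and $|z_1-z_2|<4$. Thus $z_1,z_2\in(-4,4)$, where $\Phi|_{y=0}$ is strictly convex. So $K$ is one point.

We use the variables $\xi=(y_1,y_2,z_1-z_2-\pi/2,p,s)$ and the third component $Z$ of $(2\lambda^2)^{-1}\sum_i(\gamma p_i+r_i)$. The difference $Z-(z_1+z_2)/2$ is linear in $\xi$, and
\[
dZ=v\,dt+c\sqrt\eps\,dw,\qquad v=-\frac\gamma{2\lambda^2}\sum_i\partial_zU(q_i).
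\]
The drift of $\xi$ is a stable linear map plus a bounded perturbation of size at most $C\beta|\xi|+C\kappa^2\max_i\delta(z_i)^2$.

\step{Step 1. The linear force.} Freeze $z_1-z_2=\pi/2$, replace $\chi$ by $1$, and take $\eps=1$. The transverse system is then linear. At frequency $\omega$ its response matrix for $\beta=0$ is
\[
\Gamma=\frac1{m^2-1}\begin{pmatrix}m&1\\1&m\end{pmatrix},\qquad m=2-\omega^2+\frac{i\lambda^2\omega}{\gamma+i\omega}.
\]
Put $C=\Gamma\,{\rm diag}(T_1,T_2)\Gamma^*$. Up to a factor $c/(\gamma^2+\omega^2)$, the spectral covariance of $y_i$ is $C_{ii}{\rm Id}-2\beta\sum_j{\rm Re}(\Gamma_{ij}C_{ji})\Sigma(z_j)+O(\beta^2)$. We have ${\rm tr}\,\Sigma'(z_i)\Sigma(z_j)=-2\sin(z_i-z_j)$ and $C_{12}=(T_1m+T_2\bar m)/|m^2-1|^2$. So the mean axial force is
\[
f_*=-\frac\beta2\sum_iE[y_i\cdot\Sigma'(z_i)y_i]
=c'\beta^2\eta\int\frac{{\rm Re}\,m\,({\rm Im}\,m)^2\,d\omega}{|m^2-1|^4(\gamma^2+\omega^2)}+O(\beta^3),
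\]
with $c'>0$. By rotation invariance it does not depend on $z_1+z_2$. Substitute $\omega=t/\gamma$ and let $\gamma\to\infty$. Then $m\to2+it$ and $|m\pm1|\ge c\langle t\rangle$. By dominated convergence the integral is positive for large $\gamma$. Fix $\gamma$ and a small $\beta$ with $f_*>0$.

\step{Step 2. Constant $\delta$.} Consider the periodic system in which $\delta\le1$ is constant and $\psi=1$, at $\eps=\kappa\delta^2$. For small $\beta$, a quadratic Lyapunov function for $\xi$ gives an ergodic invariant probability for $(Z\bmod2\pi,\xi)$, with $E|\xi|^4\le C\eps^2$. It has a density by hypoellipticity.

Let $\kappa\to0$, with $\delta\le1$ arbitrary. Any limit law of $(Z\bmod2\pi,\xi/\sqrt\eps)$ is stationary for the dynamics in which $Z$ is frozen and the transverse system is that of Step 1. By the moment bound, $\eps^{-1}Ev\to\gamma f_*/(2\lambda^2)$. Fix $\kappa$ so that $Ev>0$ for all $\delta\le1$. The ergodic theorem then gives $z_1,z_2\to+\infty$ almost surely.

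Now consider a chain of our family with $\delta=\delta_0$ on a half-line $[R,\infty)$. Translate the trajectories just found by a large multiple of $2\pi$. At $\eps=\kappa\delta_0^2$, this chain then tends to infinity with positive probability from a set of initial points of positive measure. Since a steady state would have a positive density, there is none.

\step{Step 3. Choice of $\delta$.} Suppose $\delta$ is defined on $[0,R_j]$ and equals $2^{-j}$ near $R_j$. Extend it by this constant. The resulting chain has no steady state at $\eps_j=\kappa4^{-j}$. Hence there is $R_j'>R_j$ such that, for any chain of the family agreeing with it on $|z|\le R_j'$, a steady state at $\eps_j$ gives mass at most $e^{-j/\eps_j}$ to $\{|x|\le j\}$. Otherwise a vague limit as $R_j'\to\infty$ would be a nonzero finite solution of $L^*\mu=0$. Beyond $R_j'$, lower $\delta$ slowly to $2^{-j-1}$, and continue.

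\step{Step 4. Existence.} Fix $\eps>0$ for the final chain, in which $\delta\to0$. Choose a positive quadratic form $Q$ with $LQ(\xi)\le C-|\xi|^2$. For $\Lambda=Z^2+Q(\xi)$,
\[
P_1\Lambda(x)-\Lambda(x)\le C+E_x\int_0^1\big(2Z(t)v(t)-|\xi(t)|^2\big)dt .
\]
Let the initial point $(Z,\xi)$ tend to infinity. If $|\xi|\ge|Z|^{2/3}$, the right side is at most $C+C|Z|-c|\xi|^2\to-\infty$.

Otherwise, outside an event of probability $Ce^{-c|Z|}$, both $Z(t)$ and $z_i(t)$ equal $Z+O(|Z|^{2/3})$ on $[0,1]$. For $t>0$, $y_i(t)$ then differs by $O(\delta(Z))$ from a Gaussian vector with a fixed nondegenerate covariance. So the expected time during which $|y_i|\le2\delta(z_i)$ tends to zero. Since
\[
\partial_zU=\kappa^2\delta^2\psi+O(\delta^2){\bf 1}_{\{|y|\le2\delta\}},
\]
the right side is at most $C-c|Z|\delta(Z)^2\to-\infty$.

Thus $P_1\Lambda\le\Lambda-1$ outside a compact set, and the first part of the proof of Proposition \ref{norm} gives a steady state $\mu_\eps$. By Step 3, $\eps_j\log\mu_{\eps_j}(B)\to-\infty$ for every bounded $B$. \qed

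\end{document}
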